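\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,mathrsfs,enumitem,hyperref}

\newcommand{\bG}{\mathbf{G}}\newcommand{\bH}{\mathbf{H}}\newcommand{\bT}{\mathbf{T}}
\newcommand{\bS}{\mathbf{S}}\newcommand{\bZ}{\mathbf{Z}}\newcommand{\bN}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}\newcommand{\bA}{\mathbf{A}}\newcommand{\bq}{\mathbf{q}}
\newcommand{\fU}{\mathfrak{U}}\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fg}{\mathfrak{g}}\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cN}{\mathcal{N}}\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}\newcommand{\cS}{\mathcal{S}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cK}{\mathcal{K}}\newcommand{\cT}{\mathcal{T}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}\newcommand{\GG}{\mathbb{G}}\newcommand{\EE}{\mathbb{E}}
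\newcommand{\Sp}{\mathbb{S}}\newcommand{\fp}{\mathbb{F}_p}
\newcommand{\scn}{^{\mathrm{sc}}}\newcommand{\ad}{^{\mathrm{ad}}}
\newcommand{\ts}{\tilde{s}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\textit{Step #1:}}
\DeclareMathOperator{\chr}{char}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\numberwithin{equation}{subsection}

\begin{document}

\title[Supersingular representations in equal characteristic]
{Admissible supersingular representations of reductive groups over local function fields}
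\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bG$ be a connected reductive group over a local field $F$ of characteristic $p$.
We show that $\bG(F)$ has an irreducible admissible supersingular representation over every
field of characteristic $p$. Together with the theorem of Herzig, Kozio\l{} and Vign\'eras for finite
extensions of $\Q_p$, this gives existence over all non-archimedean local fields.
If $\bG$ splits over a tamely ramified extension of $F$, we show moreover that every simple module
over the pro-$p$ Iwahori--Hecke algebra is the full space of invariants of an irreducible admissible
representation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a non-archimedean local field with residue characteristic $p$, let $G=\bG(F)$ for a
connected reductive $F$-group $\bG$, and let $C$ be a field of characteristic $p$. An irreducible
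admissible $C$-representation of $G$ is \emph{supercuspidal} if it is not a subquotient of a
representation parabolically induced from an irreducible admissible representation of a proper Levi
subgroup. The classification of Abe--Henniart--Herzig--Vign\'eras \cite{AHHV}, extended to
arbitrary $C$ in \cite{HenV}, builds all irreducible admissible representations out of supercuspidal
ones. It does not say whether these building blocks exist.

Supercuspidality can be read off from the invariants under a pro-$p$ Iwahori subgroup $\fU$. By
\cite{OV} and \cite{HenV}, an irreducible admissible $\pi$ is supercuspidal exactly when $\pi^\fU$ is a
\emph{supersingular} module over the Hecke algebra $\cH_C$ of $\fU$, and $\pi$ is then also called
supersingular. The first examples were found for $\GL_2(\Q_p)$ \cite{BL}, \cite{Breuil}, and
Pa\v{s}k\=unas \cite{Pas} treated $\GL_2(F)$ for every $F$. Herzig, Kozio\l{} and Vign\'eras
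\cite{HKV}, completing \cite{Vig0}, proved existence for every $\bG$ when $\chr F=0$. They expected the
same when $\chr F=p$, and recorded $\GL_2(F)$ as the only non-trivial known case. We know of no further
cases obtained since. (The recent constructions \cite{LS}, \cite{Koz} allow $\chr F=p$, but their aim is
to produce irreducible representations that are not admissible.)

We remove the hypothesis on $F$.

\begin{thmx}\label{thmA}
For every non-archimedean local field $F$ of residue characteristic $p$, every connected reductive
$F$-group $\bG$ and every field $C$ of characteristic $p$, the group $G$ has an irreducible admissible
supercuspidal $C$-representation.
\end{thmx}

This completes the answer to Question 3 of \cite{AHHVq}. What we prove is the case $\chr F=p$; for
$\chr F=0$ we quote \cite{HKV}. For most groups in equal characteristic we can also prescribe the Hecke
module exactly.

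\begin{thmx}\label{thmB}
Suppose that $\chr F=p$ and that $\bG$ splits over a tamely ramified extension of $F$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is a functor $M\mapsto V(M)$ from $\cH_C$-modules to smooth $C$-representations of $G$, with
a natural isomorphism $V(M)^\fU\cong M$.
\item Every simple $\cH_C$-module $M$ is isomorphic to $\pi^\fU$ for some irreducible admissible
$C$-representation $\pi$ of $G$. It is supercuspidal if and only if $M$ is supersingular.
\end{enumerate}
\end{thmx}

There is no condition on $p$ beyond tameness, so Theorem~\ref{thmB} applies to all split groups and
their inner forms. It shows that the functor of $\fU$-invariants has a section, although this functor
is in general not an equivalence, even on representations generated by their invariants \cite{Koz}.

Here is an outline of the proofs. The argument of \cite{HKV} uses cocompact lattices, which most groups
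lack in characteristic $p$, and it uses that quotients of admissible representations are admissible,
which fails there. We use non-cocompact lattices, and we obtain irreducible representations only as
\emph{sub}representations of admissible ones. In Section~\ref{sec:sc} we reduce Theorem~\ref{thmA} to
absolutely simple simply connected groups, by smooth induction from the image of $G\scn$. Two cases
remain.

Tamely ramified groups are treated in Section~\ref{sec:tame}. Such a group over $k((t))$ has a model
over $k[t,t^{-1}]$, and therefore a subgroup $\fU^-$ opposite to $\fU$. For $\GL_n$ it consists of the
matrices in $\GL_n(k[t^{-1}])$ that are lower unitriangular modulo $t^{-1}$. The Birkhoff
decomposition identifies the functions on $\fU^-\backslash G/\fU$ with the \emph{linear dual} of the
Hecke algebra. We cut $V(M)$ out of the $M$-valued functions on $\fU^-\backslash G$ by means of Hecke
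operators acting on the left. The geometry is that of twin buildings, due to Ronan and Tits (see
\cite{AB}). The duality is an affine counterpart of the self-injectivity of Hecke algebras of finite
reductive groups (see \cite[Ch.~6]{CE}).

Wildly ramified absolutely simple groups exist only for $p=2,3$, and the construction of $\fU^-$ does not
apply to them. In Section~\ref{sec:wild} we globalize such a group to a function field, together with an
orthogonal representation $E$ whose trace form is smaller than that of the adjoint representation. We
then consider the mod $p$ automorphic function that equals $1$ where an associated pair of Lagrangian
subspaces is transversal, and $0$ elsewhere. The inequality of trace forms implies that all sufficiently
long Hecke operators kill the translates of this function, at every place. At the given place this yields
supersingularity, and at an auxiliary place it yields admissibility. The function is the $(p-1)$-st power
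of a Pfaffian theta function (compare \cite{LaS}), and we study it through pure spinors \cite{Che} in an
infinite spin module (compare \cite{KPe}). The vanishing is in the spirit of the Chevalley--Warning
theorem, and the admissibility argument adapts Harder's proof that cusp forms have compact support
\cite{Har}.

For wildly ramified groups this second method gives existence, but it does not determine $\pi^\fU$. We
do not know whether Theorem~\ref{thmB} holds for them, or when $\chr F=0$.

\subsection{Notation}\label{sec:notation}

We write $k$ for the residue field of $F$ and $\varpi$ for a uniformizer. Algebraic $F$-groups are
written in boldface and their groups of $F$-points in italics. We attach to $\bG$:
\begin{itemize}
\item its center $\bZ(\bG)$, its adjoint group $\bG\ad$, and the simply connected cover $\bG\scn$ of its
derived group;
\item a maximal split torus $\bS$, with centralizer $Z$ and normalizer $\cN$ in $G$;
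\item the apartment $\sA$ of $\bS$ in the adjoint Bruhat--Tits building, and an alcove $\cC$ of $\sA$;
\item the Iwahori subgroup $\fB$ of $\cC$, and its pro-$p$ Sylow subgroup $\fU$.
\end{itemize}
We call $\bG$ \emph{tame} if it splits over a tamely ramified extension of $F$, and \emph{wild}
otherwise. ``Absolutely simple'' allows a finite center. Representations of $G$ are smooth, and $C$
always has characteristic $p$.

\section{Pro-\texorpdfstring{$p$}{p} Iwahori--Hecke algebras}\label{sec:hecke}

In this section and the next the characteristic of $F$ is arbitrary.

\subsection{Definitions}

Put $W(1):=\cN/(Z\cap\fU)$ and $Z_k:=(Z\cap\fB)/(Z\cap\fU)$. The group $Z_k$ is finite and commutative,
of order prime to $p$. The quotient $W(1)/Z_k$ is the extended affine Weyl group. We write $(W,\cS)$ for
the affine Coxeter system, $\ell$ for the length, and $\Omega(1)\subset W(1)$ for the subgroup of
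elements of length zero. We have $G=\bigsqcup_{w\in W(1)}\fU w\fU$.

The convolution ring $\cH:=\Z[\fU\backslash G/\fU]$ has basis $(T_w)_{w\in W(1)}$, and we put
$\cH_C:=C\otimes\cH$. It acts on the $\fU$-invariants of a representation by
\[T_wv=\sum_{g\in\fU w\fU/\fU}gv .\]
Our references use right modules; we convert them by the anti-automorphism $T_w\mapsto T_{w^{-1}}$.

Let $q_w:=|\fU w\fU/\fU|$. For $s\in\cS$ let $G_s$ be the subgroup generated by $\fU$ and
$s\fU s^{-1}$. Fix a lift $\ts\in\cN\cap G_s$ of $s$, and write $T_s:=T_{\ts}$. We use the following
facts from \cite[\S\S2--4]{Vig1} and \cite{Vig2}.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} $T_wT_{w'}=T_{ww'}$ if $\ell(ww')=\ell(w)+\ell(w')$. Hence the $T_s$ and the $T_\omega$,
$\omega\in\Omega(1)$, generate $\cH$.
\item\label{H2} There is $c_s$ in the span of the $T_t$, $t\in Z_k$, such that $T_s^*:=T_s-c_s$
satisfies $T_s^*T_s=q_sT_{\ts^2}$. For a reduced expression $w=\ts_1\cdots\ts_m\omega$, the element
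$T_w^*:=T_{s_1}^*\cdots T_{s_m}^*T_\omega$ depends only on $w$, and $T_wT_{w^{-1}}^*=q_w$.
\item\label{H3} If $Z_{k,s}\subset Z_k=\fB/\fU$ is the image of $G_s\cap\fB$, then
$c_s\equiv-|Z_{k,s}|^{-1}\sum_{t\in Z_{k,s}}T_t$ modulo $p$.
\item\label{H4} The ring $\cH$ is a finite module over its center, which is a finitely generated ring.
In particular, simple $\cH_C$-modules are finite-dimensional.
\end{enumerate}

\subsection{Supersingular modules}

To a dominant $\mu\in X_*(\bS)$ one attaches a central element $z_\mu\in\cH$. It is the sum of the
Bernstein elements $E_{\lambda(\varpi)}$ for $\lambda$ in the Weyl orbit of $\mu$. Each Bernstein
element is a product of elements $T_s$, $T_s^*$, $T_\omega$, formed by a rule that depends only on the
apartment. In $\cH_C$ we have $z_\mu z_\nu=z_{\mu+\nu}$. A finite-dimensional $\cH_C$-module is
\emph{supersingular} if $z_\mu$ acts nilpotently on it for every non-central dominant $\mu$. This
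condition is unaffected by extension of scalars and by finite restriction of scalars. For all of this see
\cite[\S6]{Vig3}.

For the rest of Section~\ref{sec:hecke}, assume that $\bG$ is absolutely simple, simply connected and
isotropic. Then $\Omega(1)=Z_k$, the Coxeter system $(W,\cS)$ is irreducible, and $G$ is generated by
$\fB$ and the $\ts$. A character of $\cH_C$ is supersingular unless it is of trivial or of sign type,
which we restate as follows.

\begin{prop}[{\cite[Thms.~1.6, 6.15]{Vig3}}]\label{prop:char}
A character $\Xi:\cH_C\to C$ is supersingular if and only if there are $s,s'\in\cS$ with $\Xi(T_s)=0$ and
$\Xi(T_{s'}^*)=0$.
\end{prop}

\subsection{Supersingular eigenvectors}

A \emph{supersingular eigenvector} is a non-zero $\fU$-invariant vector on which $\cH_C$ acts by a
supersingular character. The two lemmas below will be used in Section~\ref{sec:wild}.

\begin{lemma}\label{lem:eigen}
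Assume that $C$ contains the $|Z_k|$-th roots of unity. Let $V$ be a $C$-representation of $G$ with no
$G$-stable line, and let $0\ne v\in V^\fU$ satisfy $T_wv=0$ for all but finitely many $w$. Then
$\cH_Cv$ contains a supersingular eigenvector.
\end{lemma}

\begin{proof}
Choose $w$ of maximal length with $T_wv\ne0$. In the span of the $T_{tw}v$, $t\in Z_k$, choose $e\neq0$ on
which $Z_k$ acts by a character $\chi$. If $\ell(sw)>\ell(w)$, then $T_se=0$ by \ref{H1} and maximality.
This occurs for at least one $s$, since $W$ is infinite. If $\ell(sw)<\ell(w)$, then each $T_{tw}$ lies in
$T_s\cH$, so $T_s^*e=0$ by \ref{H2}. Hence $\cH_C$ acts on $e$ by a character. By
Proposition~\ref{prop:char} it remains to exclude that $T_s^*e\ne0$ for all $s$.

In that case $T_se=0$ and $\chi(c_s)\ne0$ for all $s$. By \ref{H3} the group $G_s\cap\fB$ fixes $e$.
Since $G_s=(G_s\cap\fB)\sqcup\fU\ts(G_s\cap\fB)$, we get
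\[e=e+T_se=\sum_{g\in G_s/(G_s\cap\fB)}ge,\]
so $G_s$ fixes $e$. The line $Ce$ is then stable under $\fB$ and all $\ts$, hence under $G$. This is a
contradiction.
\end{proof}

The next lemma is a form of the fact that supersingular modules do not map to parabolic inductions
(compare \cite{OV}).

\begin{lemma}\label{lem:jacquet}
Suppose that $V$ is generated by a supersingular eigenvector $e$, and let $N$ be the unipotent radical of
a proper parabolic subgroup of $G$. Then the space of coinvariants $V_N$ is zero.
\end{lemma}

\begin{proof}
We must show that each $ge$ has image zero in $V_N$. Replacing $N$ by $g^{-1}Ng$, we may take $g=1$. By
the Iwasawa decomposition we may then conjugate by an element of $\fU$ and assume that the roots of $N$
are the $\alpha$ with $\ang{\alpha,\lambda}>0$, for some non-zero $\lambda\in X_*(\bS)$.

Put $z:=\lambda(\varpi)$. Then $\fU z\fU=(\fU\cap N)z\fU$, so $T_zv$ and $q_zzv$ have the same image in
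the $N$-coinvariants, for any $\fU$-invariant vector $v$ in any $\Z[G]$-module. Apply this to
$v=T^*_{z^{-1}}[\fU]$ in $\Z[G/\fU]$. By \ref{H2}, the elements $q_z[\fU]$ and $q_zzT^*_{z^{-1}}[\fU]$ have
the same image in $\Z[N\backslash G/\fU]$. This group is torsion-free, so we may cancel $q_z$. Sending
$[\fU]$ to $e$, we find that $e$ and $zT^*_{z^{-1}}e$ have the same image in $V_N$.

The image of $z$ in $W$ has infinite order, so its reduced expressions involve every element of $\cS$.
Hence $T^*_{z^{-1}}e=0$ by Proposition~\ref{prop:char}.
\end{proof}

\section{On supercuspidal representations}\label{sec:sc}

Let $\bG$ again be any connected reductive group.

\subsection{Supercuspidality criterion}

The following statement holds for $F$ of any characteristic. It rests on \cite{OV} and \cite{HenV}.

\begin{prop}[{\cite[Prop.~3.1.3]{HKV}}]\label{prop:crit}
For an irreducible admissible $C$-representation $\pi$ of $G$, the following are equivalent:
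\textup{(i)} $\pi$ is supercuspidal; \textup{(ii)} $\pi^\fU$ is supersingular; \textup{(iii)} $\pi^\fU$ has
a non-zero supersingular submodule.
\end{prop}

We also recall a standard lemma.

\begin{lemma}\label{lem:sub}
Let $V\ne0$ be a $C$-representation of $G$ with $\dim V^\fU<\infty$. Then $V$ is admissible and has an
irreducible subrepresentation.
\end{lemma}

\begin{proof}
Every non-zero smooth $C$-representation of the pro-$p$ group $\fU$ has non-zero invariants. A linear
projection $V\to V^\fU$ gives a $\fU$-map $V\to C^\infty(\fU,V^\fU)$. It is injective on invariants, hence
injective, so $V$ is admissible. Choose a non-zero subrepresentation $V'$ with $\dim V'^{\fU}$ minimal. Then
$V'^{\fU}$ generates an irreducible subrepresentation.
\end{proof}

\subsection{Reduction to an absolutely simple simply connected group}

Write $\bG\scn=\prod_i\Res_{F_i/F}\bG_i$, where the $F_i/F$ are finite separable and the $\bG_i$ are
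absolutely simple and simply connected. When $\chr F=p$, the image of $G\scn$ in $G\ad$ need not be open,
and the reduction in \cite[\S3.3]{HKV} is not available. We use the following instead.

\begin{prop}\label{prop:red}
Suppose that, for each isotropic $\bG_i$, the group $\bG_i(F_i)$ has an irreducible admissible supercuspidal
representation with trivial action of the center, over some finite field of characteristic $p$. Then $G$
has an irreducible admissible supercuspidal $C$-representation for every $C$.
\end{prop}

\begin{proof}
\step1 We construct a representation of $G\scn$.

Let $\pi_i$ be the given representation, or the trivial one if $\bG_i$ is anisotropic. Restriction of
scalars from $F_i$ to $F$ changes neither the group of points nor its parabolic subgroups, so $\pi_i$ is
supercuspidal for $\Res_{F_i/F}\bG_i$. View the $\pi_i$ as $\fp$-representations, and put
$\pi_0:=C\otimes_{\fp}\bigotimes_i\pi_i$. The center of $G\scn$ acts trivially on $\pi_0$. The Hecke ring
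$\cH\scn$, its elements $z_\mu$ and the space $M_0:=\pi_0^{\fU\scn}$ are the tensor products of the
corresponding objects for the factors. By Proposition~\ref{prop:crit}, $M_0$ is non-zero,
finite-dimensional and supersingular.

\step2 We induce to $G$.

Let $\iota:G\scn\to G$ be the natural map. Let $V$ be the space of functions $f:G\to\pi_0$ that are right
invariant under some open subgroup and satisfy
\[f(\iota(h)zg)=hf(g)\qquad(h\in G\scn,\ z\in Z(G),\ g\in G).\]

We check that $V\ne0$. Suppose that $\iota(h)\in Z(G)\fU$. Then $h$ fixes $\cC$ pointwise, so
$h\in\fB\scn$, and the image of $h$ in $G\ad$ lies in a pro-$p$ group. Thus the prime-to-$p$ part of $h$ is
central, while its $p$-part lies in $\fU\scn$. So $h$ fixes $M_0$. For $v\in M_0$ the formula
$f(\iota(h)zu)=hv$, with $u\in\fU$, therefore defines an element of $V^\fU$ supported on
$\iota(G\scn)Z(G)\fU$.

The subgroup $\iota(G\scn)Z(G)\fU$ has finite index in $G$, with coset representatives $\omega$ in
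$\Omega(1)$. Indeed $G=\iota(G\scn)\Omega(1)\fU$, and $X_*(\bS\scn)$ and the central cocharacters together
generate a subgroup of finite index in $W(1)$. An element $f\in V^\fU$ is determined by the finitely many
values $f(\omega)=(T_\omega f)(1)$, and these lie in $M_0$. Hence $V^\fU$ is finite-dimensional, and the kernel
of the evaluation map $\mathrm{ev}:V^\fU\to M_0$, $f\mapsto f(1)$, contains no non-zero $\cH$-submodule.

\step3 The module $V^\fU$ is supersingular.

The map $\iota$ identifies the apartments and the root groups of $G\scn$ and $G$. So it induces bijections
$\fU\scn w\fU\scn/\fU\scn\to\fU\iota(w)\fU/\fU$. It follows that $T_w\mapsto T_{\iota(w)}$ is a ring
homomorphism $\cH\scn\to\cH$ and that $\mathrm{ev}$ is $\cH\scn$-linear. By \ref{H2} this homomorphism
respects the $T_w^*$, and hence it respects the $z_\mu$.

Let $\mu\in X_*(\bS\scn)$ be dominant and non-zero. For large $m$ the $\cH$-submodule $z_\mu^mV^\fU$ lies
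in the kernel of $\mathrm{ev}$, so it is zero. Any non-central dominant $\nu\in X_*(\bS)$ has a positive
multiple that is the sum of such a $\mu$ and a central cocharacter. So $z_\nu$ is also nilpotent on
$V^\fU$. We conclude by Lemma~\ref{lem:sub} and Proposition~\ref{prop:crit}.
\end{proof}

\section{Proof of the main theorem for tame groups}\label{sec:tame}

From now on $F=k((t))$. In \S\S\ref{sec:model}--\ref{sec:VM}, $\bG$ is any tame connected reductive group.

\subsection{A model over Laurent polynomials}\label{sec:model}

By \cite[5.1.10]{BT} there is an $F$-torus $\bS'\supset\bS$ that becomes a maximal split torus over the
maximal unramified extension of $F$. Over that extension $\bG$ is quasi-split. So the centralizer $\bT$ of
$\bS'$ is a maximal torus, and it splits over a tame extension $F'/F$. We may take $F'=k'((u))$, where
$u^e=t$, $p\nmid e$, and $k'$ contains the $e$-th roots of unity. Put
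\[\Gamma:=\Gal(F'/F),\qquad R:=k'[u,u^{-1}],\qquad F'_\infty:=k'((u^{-1})).\]
The group $\Gamma$ preserves $R$ and acts on $F'_\infty$. It also preserves the decomposition
$F'^\times=R^\times\times(1+uk'[[u]])$.

Let $(\bH,\bT_H)$ be the split pair over $k$ with the root datum of $(\bG,\bT)$, and let
$\bA:=\Aut(\bH,\bT_H)$. An isomorphism $(\bG,\bT)_{F'}\cong(\bH,\bT_H)_{F'}$ gives a cocycle
$\Gamma\to\bA(F')$.

\begin{lemma}
The isomorphism can be chosen so that this cocycle takes values in $\bA(R)$.
\end{lemma}

\begin{proof}
The group $\bA$ is an extension of a constant group by the split torus $\bT_H\ad$. Hence
$\bA(F')=D\rtimes\bA(R)$, where $D:=X_*(\bT_H\ad)\otimes(1+uk'[[u]])$. Write the cocycle as
$d_\gamma a_\gamma$ accordingly. Then $a$ is a cocycle, and $d$ is a cocycle for the $a$-twisted action on
$D$. The group $D$ is complete for a $\Gamma$-stable filtration whose graded pieces are $k'$-vector spaces
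with semilinear action. These have trivial $H^1$, by Hilbert's Theorem 90 and because the inertia subgroup
of $\Gamma$ has order prime to $p$. So $d$ is a coboundary.
\end{proof}

Fix such an isomorphism, and write $\bT$ for $\bT_H$. We let $\Gamma$ act on $\bH(F')$, $\bH(R)$ and
$\bH(F'_\infty)$ by the twisted action, so that $G=\bH(F')^\Gamma$.

Identify the apartment $\sA'$ of $\bT$ over $F'$ with $X_*(\bT\ad)\otimes\R$, so that its affine roots are the
functions $b=\beta+j$ with $\beta$ a root of $\bH$ and $j\in\Z$. Choose root homomorphisms
$\epsilon_\beta$ over $k$, and put $X_b:=\epsilon_\beta(k'u^j)$. Since $R^\times=k'^\times u^{\Z}$, the groups
$\Gamma$ and $N_\bH(\bT)(R)$ permute the $X_b$, compatibly with their action on $\sA'$. For $x\in\sA'$ define:
\begin{itemize}
\item $H_x\subset\bH(F')$, the closed subgroup generated by $T_+:=X_*(\bT)\otimes(1+uk'[[u]])$ and the $X_b$
with $b(x)>0$;
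\item $H_x^\infty\subset\bH(F'_\infty)$, the closed subgroup generated by
$X_*(\bT)\otimes(1+u^{-1}k'[[u^{-1}]])$ and the $X_b$ with $b(x)<0$;
\item $H_x^-:=H_x^\infty\cap\bH(R)$, viewed as a subgroup of $\bH(F')$.
\end{itemize}
The first two are Moy--Prasad groups of depth $0+$, for the two completions of $R$. In particular they have
Iwahori factorizations.

We use tame descent in the following form \cite[\S12.9]{KP}: we have $\sA=(\sA')^\Gamma$, and if $x$ lies in
an alcove of $\sA$, then $\fU_x:=H_x^\Gamma$ is the pro-$p$ Iwahori subgroup of that alcove. For such $x$ we
put $\fU_x^-:=(H_x^-)^\Gamma\subset G$. Finally let
\[\cN_0:=N_\bH(\bT)(R)^\Gamma .\]
This is a subgroup of $\cN$, because $\bS$ is the maximal split subtorus of the $F$-torus $\bT$.

\begin{lemma}\label{lem:N0}
The map $\cN_0\to W(1)$ is surjective.
\end{lemma}

\begin{proof}
Let $n\in\cN$. Both $\bS'$ and $n\bS'n^{-1}$ extend to maximal tori of the Iwahori group scheme of the
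centralizer of $\bS$. The special fiber of this scheme is solvable, so the reductions of the two tori are
conjugate by a $k$-point of its unipotent radical. The transporter is smooth, so the tori themselves are
conjugate under $Z\cap\fU$. We may therefore assume that $n$ normalizes $\bT$. Now
$N_\bH(\bT)(F')=T_+\rtimes N_\bH(\bT)(R)$, compatibly with $\Gamma$, and $T_+^\Gamma\subset Z\cap\fU$.
\end{proof}

From now on we take the lifts $\ts$ in $\cN_0$.

\subsection{The opposite subgroup}

The next two subsections verify the properties of a twin $BN$-pair that we need; compare
\cite[Chs.~6, 8]{AB}. Call $x\in\sA$ \emph{generic} if it lies in an alcove and every affine root of $\sA'$
that vanishes at $x$ vanishes on all of $\sA$. Generic points are dense in $\sA$.

\begin{lemma}\label{lem:fact}
Let $x,x'\in\sA$ be generic, and put
\[Y(x,x'):=\Big(\prod_{b(x)>0>b(x')}X_b\Big)^\Gamma .\]
This is a finite subgroup of $\fU_x\cap\fU^-_{x'}$, and multiplication gives bijections
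\[Y(x,x')\times(\fU_x\cap\fU_{x'})\to\fU_x,\qquad Y(x,x')\times(\fU_x^-\cap\fU_{x'}^-)\to\fU_{x'}^- .\]
\end{lemma}

\begin{proof}
The set of $b$ with $b(x)>0>b(x')$ is finite and $\Gamma$-stable, and the gradient of each such $b$ is
positive on $x-x'$. By Chevalley's commutator formula the product $Y'$ of the corresponding $X_b$ is a group.
Let $N\subset\bH(F')$ be the unipotent subgroup whose roots are the $\beta$ with $\beta(x-x')>0$, and let $P$ be
the opposite parabolic subgroup. Then
\[H_x=(H_x\cap N)(H_x\cap P),\qquad H_x\cap P\subset H_{x'},\qquad H_{x'}\cap N\subset H_x\cap N.\]
By genericity, no affine root vanishes at exactly one of $x,x'$. Comparing coordinates in the root groups,
we see that $Y'\cap H_{x'}=1$ and $|Y'|=[H_x\cap N:H_{x'}\cap N]$. So
$Y'\times(H_x\cap H_{x'})\to H_x$ is bijective.

The same argument over $F'_\infty$ shows that $Y'\times(H_x^\infty\cap H_{x'}^\infty)\to H_{x'}^\infty$ is
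bijective. As $Y'\subset\bH(R)$, so is $Y'\times(H_x^-\cap H_{x'}^-)\to H_{x'}^-$. These bijections are
$\Gamma$-equivariant, and we take fixed points.
\end{proof}

If $x$ and $x'$ are generic and lie in the same alcove, then $\fU_x=\fU_{x'}$. Lemma~\ref{lem:fact} then gives
$Y(x,x')=1$ and $\fU_{x'}^-\subset\fU_x^-$. By symmetry, $\fU_x^-$ depends only on the alcove $\cD$ containing
the generic point $x$. We write $\fU_\cD$ and $\fU_\cD^-$ for the two groups, and $\fU^-:=\fU^-_\cC$. For
$n\in\cN_0$ we have $n\fU_\cD^-n^{-1}=\fU^-_{n\cD}$.

Let $a\subset\sA$ be a half-apartment bounded by a wall. Let $Y_a$ be the group of $\Gamma$-fixed points in the
product of the $X_b$, where $b$ runs over the affine roots that vanish on the wall and are positive in the
interior of $a$. Then $nY_an^{-1}=Y_{na}$ for $n\in\cN_0$, and
\begin{equation}\label{eq:Ya}
Y_a\subset\fU_\cD^-\quad\text{whenever }\cD\not\subset a .
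\end{equation}

For $s\in\cS$, let $a_s\supset\cC$ be the half-apartment bounded by the wall of $s$. Put $Y_s:=Y_{a_s}$ and
$Y_s^-:=\ts Y_s\ts^{-1}=\ts^{-1}Y_s\ts$. Take generic points $x\in\cC$ and $x'\in s\cC$ close to a general point
of the common panel. Then $Y(x,x')=Y_s$ and $Y(x',x)=Y_s^-$. Lemma~\ref{lem:fact} shows that $Y_s$ represents
$\fU/(\fU\cap\ts\fU\ts^{-1})$ and that $Y_s^-$ represents $(\fU^-\cap\ts^{-1}\fU^-\ts)\backslash\fU^-$. Hence
\begin{equation}\label{eq:both}
\fU\ts\fU=\bigsqcup_{y\in Y_s}y\ts\,\fU,\qquad
\fU^-\ts\fU^-=\bigsqcup_{y\in Y_s}\fU^-y\ts .
\end{equation}
The essential point is that the same representatives serve on both sides.

\subsection{The Birkhoff decomposition}

\begin{lemma}\label{lem:mult}
Let $n\in\cN_0$, $s\in\cS$ and $y\in Y_s$. If $y=1$ or $\ell(ns)<\ell(n)$, then $ny\ts\in\fU^-n\ts$.
Otherwise $ny\ts\in\fU^-n'\fU$ for some $n'\in\cN_0$ with $\ell(n')=\ell(n)$.
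\end{lemma}

\begin{proof}
The case $y=1$ is trivial. If $\ell(ns)<\ell(n)$, then $\cC\not\subset na_s$, so $nyn^{-1}\in\fU^-$ by
\eqref{eq:Ya}.

Suppose that $\ell(ns)>\ell(n)$ and $y\ne1$. Then $\cC\subset na_s$, so $nY_s^-n^{-1}\subset\fU^-$ by
\eqref{eq:Ya}. The cosets of $\fB$ in the group $\fB\cup\fB\ts\fB$ are $\fB$ and the $y'\ts\fB$ with
$y'\in Y_s$, and these are distinct. Multiplying on the left by $\ts$, we see that the cosets other than
$\ts\fB$ are the $y^-\fB$ with $y^-\in Y_s^-$. Thus $y\ts\in Y_s^-\fB$, and
$ny\ts\in\fU^-n\fB=\fU^-n(\cN_0\cap\fB)\fU$.
\end{proof}

\begin{prop}\label{prop:birk}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $G=\bigsqcup_{n\in\cN_0}\fU^-n\fU$, and $\cN_0\to W(1)$ is an isomorphism.
\item For $n\in\cN_0$, each coset $g\fU\subset\fU n\fU$ other than $n\fU$ lies in $\fU^-n'\fU$ for some
$n'\in\cN_0$ with $\ell(n')<\ell(n)$.
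\end{enumerate}
\end{prop}

\begin{proof}
Write $n=\ts_1\cdots\ts_m\omega$, with $m=\ell(n)$ and $\omega\in\cN_0$ of length zero. The cosets in
$\fU n\fU$ are represented by the products $y_1\ts_1\cdots y_m\ts_m\omega$ with $y_i\in Y_{s_i}$. By
\eqref{eq:both} and Lemma~\ref{lem:mult}, right multiplication by $y_i\ts_i$ takes an element of
$\fU^-n_1\fU$ into some $\fU^-n_2\fU$ with $\ell(n_2)\le\ell(n_1)+1$. At the first index with $y_i\ne1$, the
length does not increase, again by Lemma~\ref{lem:mult}. This proves (ii). With Lemma~\ref{lem:N0} it also
shows that the sets $\fU^-n\fU$ cover $G$.

For disjointness, suppose that $g^-n=n'g$ with $g^-\in\fU^-$, $g\in\fU$ and $n,n'\in\cN_0$. Choose a faithful
representation $E=\bigoplus_\chi E_\chi$ of $\bH_{k'}$, decomposed into weight spaces. Let
$\tilde x\in X_*(\bT)\otimes\R$ lift a generic point of $\cC$, and give the summand $u^jE_\chi$ of
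$E\otimes F'$ the degree $j+\ang{\chi,\tilde x}$. Then $n$ and $n'$ permute these summands. On
$E\otimes R$, the operator $g-1$ strictly raises degrees and $g^--1$ strictly lowers them.

Let $0\ne v\in u^jE_\chi$. Then $n'v$ is one of the components of $n'gv$. On the other hand,
$n'gv=g^-nv$ is $nv$ plus terms of lower degree. So either $n'v=nv$ or $\deg n'v<\deg nv$. The equation
$(g^-)^{-1}n'=ng^{-1}$ gives the same alternative with $n$ and $n'$ exchanged. Hence $n'v=nv$ for all such $v$,
and $n=n'$. In particular $\cN_0\cap\fU=1$, so $\cN_0\to W(1)$ is injective.
\end{proof}

\subsection{Representations with prescribed invariants}\label{sec:VM}

Let $M$ be an $\cH_C$-module. Let $\cF(M)$ be the space of functions $f:\fU^-\backslash G\to M$ that are right
invariant under some open subgroup, with $G$ acting by right translation. The Hecke ring now acts in two
ways. We write $T*f$ for its action on $\cF(M)^\fU$ coming from $G$, and $T\circ f$ for its action on the
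values of $f$. Define
\[\Phi:\cF(M)^\fU\to\Hom_\Z(\cH,M),\qquad\Phi(f)(T):=(T*f)(1).\]

\begin{lemma}\label{lem:dual}
The map $\Phi$ is bijective.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:birk}(i), restriction identifies $\cF(M)^\fU$ with the space of all functions
$\cN_0\to M$, and the $T_n$ with $n\in\cN_0$ form a basis of $\cH$. By Proposition~\ref{prop:birk}(ii),
\[\Phi(f)(T_n)=f(n)+\sum_{\ell(n')<\ell(n)}a_{n,n'}f(n'),\]
where the sum is finite and the integers $a_{n,n'}$ do not depend on $f$. This system has a unique solution
$f$ for any prescribed left-hand sides, by induction on the length.
\end{proof}

Let $\Sigma\subset\cN_0$ consist of the $\ts$ and the elements of length zero. For $n\in\Sigma$ put
$R_n:=Y_s\ts$ if $n=\ts$, and $R_n:=\{n\}$ if $\ell(n)=0$. By \eqref{eq:both}, the set $R_n$ represents both
$\fU n\fU/\fU$ and $\fU^-\backslash\fU^-n\fU^-$. By the second property, the formula
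\[(L_nf)(g):=\sum_{h\in R_n}f(hg)\]
defines a $G$-endomorphism $L_n$ of $\cF(M)$. By the first property,
\begin{equation}\label{eq:LR}
(L_nf)(1)=(T_n*f)(1)\qquad\text{for all }f\in\cF(M)^\fU .
\end{equation}
We define
\[V(M):=\{f\in\cF(M):L_nf=T_n\circ f\ \text{ for all }n\in\Sigma\}.\]
This is a subrepresentation of $\cF(M)$, and it is functorial in $M$.

\begin{proof}[Proof of Theorem~\ref{thmB}]
(i) Let $f\in\cF(M)^\fU$, $n\in\Sigma$ and $T\in\cH$. Since $L_n$ commutes with $G$, equation \eqref{eq:LR}
gives
\[\Phi(L_nf)(T)=\big(L_n(T*f)\big)(1)=\big(T_n*(T*f)\big)(1)=\Phi(f)(T_nT).\]
Clearly $\Phi(T_n\circ f)(T)=T_n\cdot\Phi(f)(T)$. The $T_n$ with $n\in\Sigma$ generate $\cH$, so by
Lemma~\ref{lem:dual} the map $\Phi$ identifies $V(M)^\fU$ with $\Hom_\cH(\cH,M)$. In other words,
$f\mapsto f(1)$ is a bijection $V(M)^\fU\to M$. It is $\cH_C$-linear, because
$(T*f)(1)=\Phi(f)(T)=T\cdot f(1)$.

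(ii) Let $M$ be simple, and let $\pi\subset V(M)$ be the subrepresentation generated by $V(M)^\fU$. Then
$\pi^\fU\cong M$. So $\pi$ is admissible, by \ref{H4} and Lemma~\ref{lem:sub}. A non-zero subrepresentation of
$\pi$ has non-zero $\fU$-invariants. These must be all of $\pi^\fU$, so $\pi$ is irreducible. The last
assertion is Proposition~\ref{prop:crit}.
\end{proof}

\subsection{Reduction to wild groups}

\begin{cor}\label{cor:tame}
If $\bG$ is tame, absolutely simple, simply connected and isotropic, then $G$ has an irreducible admissible
supercuspidal $\fp$-representation on which $Z(G)$ acts trivially.
\end{cor}

\begin{proof}
Every function $\cS\to\{0,-1\}$ defines a character of $\cH_{\fp}$, with the given values on the $T_s$ and
with $T_t\mapsto1$ for $t\in Z_k$ \cite[Thm.~1.6]{Vig3}. This character sends $c_s$ to $-1$. Choose a
non-constant function. The character is then supersingular by Proposition~\ref{prop:char}, and we apply
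Theorem~\ref{thmB}(ii) to it. The center lies in $\fB$, so it acts trivially on $\pi^\fU$, hence on $\pi$.
\end{proof}

The corresponding result for wild groups is Theorem~\ref{thm:wild} below. Granting it, we deduce the main
theorem.

\begin{proof}[Proof of Theorem~\ref{thmA}]
If $\chr F=0$, this is \cite[Thm.~A]{HKV}. If $\chr F=p$, each field $F_i$ in Proposition~\ref{prop:red} is a
field of Laurent series over a finite field. The hypothesis of that proposition holds by
Corollary~\ref{cor:tame} when $\bG_i$ is tame over $F_i$, and by Theorem~\ref{thm:wild} when it is wild.
\end{proof}

\section{Supersingular representations of wild groups}\label{sec:wild}

Throughout this section $F=k((t))$, and $\bG$ is wild, absolutely simple, simply connected and isotropic.

\subsection{A small orthogonal representation}

The group $\bG$ becomes quasi-split over an unramified extension. So it is wild precisely because wild
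inertia acts non-trivially on its Dynkin diagram. By the classification over local fields \cite[\S4]{Tits},
we are in one of the following cases:
\begin{enumerate}
\item[(A)] $p=2$, and $\bG$ is the special unitary group of a hermitian form in $n\ge3$ variables over a
ramified separable quadratic extension;
\item[(D)] $p=2$, and $\bG$ has type ${}^2\mathrm{D}_n$ with $n\ge4$;
\item[(E)] $p=2$, and $\bG$ is quasi-split of type ${}^2\mathrm{E}_6$;
\item[(T)] $p=3$, and $\bG$ is quasi-split of type ${}^3\mathrm{D}_4$ or ${}^6\mathrm{D}_4$.
\end{enumerate}
In all cases
\begin{equation}\label{eq:center}
Z(G)=1 .
\end{equation}
Indeed, in case (D) the center is infinitesimal. In cases (A) and (E) its geometric points form a group of
odd order, on which an element of inertia acts by inversion. In case (T) they form a group $(\Z/2)^2$, on
which an element of inertia acts with order $3$.

For an algebraic representation $E$ and a cocharacter $\lambda$ of a maximal torus, put
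\[b_E(\lambda):=\sum_\chi\dim E_\chi\cdot\ang{\chi,\lambda}^2 .\]
This is a Weyl-invariant quadratic form in $\lambda$. It is therefore a multiple of the positive definite form
$b_\fg$ attached to the Lie algebra $\fg$. We call a quadratic form \emph{non-degenerate} if its polar
bilinear form is non-degenerate.

\begin{lemma}\label{lem:global}
There exist a global function field $K$ with a place $x$ such that $K_x=F$, an isotropic $K$-group $\GG$ with
$\GG_F\cong\bG$, and a non-trivial $K$-representation $E$ of $\GG$ with a non-degenerate invariant quadratic
form $Q$, such that $b_E=\kappa\, b_\fg$ with $\kappa<1$.
\end{lemma}

\begin{proof}
Let $F^h$ be the algebraic closure of $k(t)$ in $F$. It is the henselization of $k(t)$ at $t=0$, and it has
the same absolute Galois group as $F$. For a smooth affine $F^h$-group $\bA$, the map
$H^1(F^h,\bA)\to H^1(F,\bA)$ is bijective \cite[Prop.~3.5.3]{GGMB}, and likewise for finite separable
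extensions of $F^h$. Taking for $\bA$ the automorphism group of the split form, we descend $\bG$ to an
$F^h$-group $\GG$. Taking projective linear groups, we see that Brauer groups and indices are unchanged by
completion. The varieties of parabolic subgroups are smooth, so they have $F^h$-points whenever they have
$F$-points. Thus $\GG$ is isotropic and has the same description as $\bG$ in the list above.

It suffices to construct $(E,Q)$ over $F^h$, since all the data then descend to a finite extension
$K\subset F^h$ of $k(t)$. Below, $b_m$ denotes the form attached to the standard $m$-dimensional
representation of the split group.

(A) Let $E$ be the hermitian space, viewed over $F^h$, with $Q(v)=h(v,v)$ for the hermitian form $h$. Then
$b_E=2b_n$ and $b_\fg=2n\,b_n$.

(D) The highest weight of the $2n$-dimensional representation is Galois-invariant. Its Tits algebra has
exponent at most $2$, hence index at most $2$. By \cite{Tits71}, the sum $E_0$ of two copies of that
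representation is defined over $F^h$. Let $E=E_0\oplus E_0^*$ with the hyperbolic form. Then $b_E=4b_{2n}$
and $b_\fg=(2n-2)b_{2n}\ge6b_{2n}$.

(E) Let $\bH$ be the split group over $\mathbb F_2$, with pinned involution $\tau$ and a $27$-dimensional
minuscule representation $E_0$. There is a unique isomorphism $j:E_0\to E_0^*$ over $\mathbb F_2$ with
$j(\tau(h)v)=h\,j(v)$ for $h\in\bH$. By uniqueness, $j$ equals its transpose. The involution
$(v,\phi)\mapsto(j^{-1}\phi,jv)$ of $E_0\oplus E_0^*$ therefore preserves the hyperbolic form $\phi(v)$, and
it is compatible with $\tau$. Twisting by the quadratic extension that splits $\GG$ gives $(E,Q)$. Here
$b_E=2b_{27}$ and $b_\fg=4b_{27}$.

(T) Let $F_3/F^h$ be the separable cubic extension defined by the stabilizer of an outer vertex of the
Dynkin diagram. Over $F_3$ the group $\GG$ is the spin group of a non-degenerate quadratic space $(E,Q_0)$ of
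dimension $8$. View $E$ over $F^h$, and put $Q=\Tr_{F_3/F^h}\circ\,Q_0$. Then $b_E=3b_8$ and $b_\fg=6b_8$.
\end{proof}

We fix these data. For a place $y$ of $K$ we put $G_y:=\GG(K_y)$, so that $G_x=G$. Each $\GG_{K_y}$ is
absolutely simple, simply connected and isotropic, so all of Section~\ref{sec:hecke} applies to it.

\subsection{Theta functions}

Let $\A$ be the ring of adeles of $K$, and let $\psi:\A/K\to\fp$ be a non-zero continuous homomorphism. On the
$\fp$-vector space $\EE:=E\otimes_K\A$ we have the $\GG(\A)$-invariant quadratic form $\bq:=\psi\circ Q$. Its
polar form $(\ ,\ )$ identifies $\EE$ with its Pontryagin dual. The discrete subgroup $E\subset\EE$ satisfies
$E^\perp=E$ and $\bq|_E=0$. A \emph{Lagrangian lattice} is a compact open subgroup $L\subset\EE$ with
$L^\perp=L$ and $\bq|_L=0$.

\begin{lemma}\label{lem:lagr}
There is a Lagrangian lattice $L$ with $L\cap E=0$.
\end{lemma}

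\begin{proof}
Choose a compact open subgroup $L_0$ with $\bq|_{L_0}=0$ and $L_0\cap E=0$. Then $L_0^\perp/L_0$ is a finite
non-degenerate quadratic space. The image of $E\cap L_0^\perp$ in it is totally singular and equal to its own
orthogonal, so it has a totally singular complement. Let $L$ be the preimage of such a complement.
\end{proof}

For a Lagrangian lattice $L$, define $\theta_L:\GG(K)\backslash\GG(\A)\to\fp$ by
\[\theta_L(g):=\begin{cases}1&\text{if }gL\cap E=0,\\0&\text{otherwise.}\end{cases}\]
Under right translation we have $h\theta_L=\theta_{hL}$, and the stabilizer of $L$ in $\GG(\A)$ is open. So the
$C$-span $\Theta$ of all the $\theta_L$ is a smooth representation of $\GG(\A)$. It is non-zero by
Lemma~\ref{lem:lagr}.

\begin{lemma}\label{lem:noline}
For every place $y$, the space $\Theta$ contains no $G_y$-stable line.
\end{lemma}

\begin{proof}
Suppose that $f=\sum_ic_i\theta_{L_i}$ spans such a line, and that $f(g)\ne0$. Then $f$ vanishes nowhere on
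$gG_y$. Choose an open subgroup $L_y\times L^y\subset\bigcap_iL_i$, where the superscript denotes the part away
from $y$.

Since $\GG$ is isotropic and $E$ is non-trivial and self-dual, there are a $K$-rational cocharacter $\lambda$
and a non-zero $v\in E$ of positive $\lambda$-weight. By Riemann--Roch we may scale $v$ so that it lies in
$g^yL^y$ away from $y$. Let $\varpi_y$ be a uniformizer of $K_y$. For large $m$ we have
$\lambda(\varpi_y)^mv\in L_y$. Then $g':=g^y\lambda(\varpi_y)^{-m}\in gG_y$ satisfies $v\in g'L_i$ for all $i$.
So $f(g')=0$, a contradiction.
\end{proof}

\subsection{Spinors}

Let $\Cl$ be the Clifford algebra of $(\EE,\bq)$ over $\fp$. Thus $v^2=\bq(v)$ and $vv'+v'v=(v,v')$ for
$v,v'\in\EE$. For a Lagrangian lattice $L$ put $\Sp_L:=\Cl/\Cl\cdot L$. The graded space of $\Sp_L$ for the
degree filtration is the exterior algebra $\bigwedge(\EE/L)$, on which elements of $L$ act by contractions. As
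$L^\perp=L$, suitable contractions take any non-zero element of $\Sp_L$ to a non-zero multiple of $1$. So
$\Sp_L$ is a simple $\Cl$-module.

Fix a Lagrangian lattice $L_*$, and put $\Sp:=\Sp_{L_*}$. The stabilizer of $L_*$ in $\GG(\A)$ acts on $\Sp$ by
$g(v_1\cdots v_d\cdot1)=(gv_1)\cdots(gv_d)\cdot1$. Given another Lagrangian lattice $L$, choose
$v_1,\dots,v_d\in L$ lifting a basis of $L/(L\cap L_*)$, and put
\[s_L:=v_1\cdots v_d\cdot1\in\Sp,\qquad\sigma_L:=s_L^{\otimes(p-1)}\in\Sp^{\otimes(p-1)} .\]
Elements of $L$ anticommute and have square zero. It follows that $s_L$ is killed by $L$ and is well defined up
to $\fp^\times$. Its leading term shows that it is non-zero. So $\sigma_L$ is independent of all choices, and
$g\sigma_L=\sigma_{gL}$ whenever $g$ stabilizes $L_*$.

The following is an adelic version of the transversality criterion for pure spinors \cite[Ch.~III]{Che}.

\begin{lemma}\label{lem:spinor}
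There is a linear map from $\Sp^{\otimes(p-1)}$ to the space of functions $\GG(\A)\to\fp$ that sends $\sigma_L$
to $\theta_L$ for every Lagrangian lattice $L$.
\end{lemma}

\begin{proof}
Fix $g\in\GG(\A)$, and put $\Lambda:=g^{-1}E$. Suppose that $L\cap\Lambda=0$. Then $\EE=\Lambda\oplus L$ by
duality, so $\Sp_L=\bigwedge\Lambda$. The map $\Sp_L\to\Sp$, $1\mapsto s_L$, is an isomorphism, since both
modules are simple. Hence $\Sp=\fp s_L\oplus\Lambda\Sp$. Such an $L$ exists by Lemma~\ref{lem:lagr}, so
$\Lambda\Sp$ is the kernel of a non-zero linear form $\phi_g$ on $\Sp$. Moreover $\phi_g(s_L)\ne0$ whenever
$L\cap\Lambda=0$.

If instead $0\ne v\in L\cap\Lambda$, choose $v'\in\EE$ with $(v,v')=1$. Then
$s_L=(vv'+v'v)s_L=vv's_L\in\Lambda\Sp$. In both cases $\theta_L(g)=\phi_g(s_L)^{p-1}$. So the map
$\sigma\mapsto\big(g\mapsto\phi_g^{\otimes(p-1)}(\sigma)\big)$ has the required property.
\end{proof}

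\subsection{Vanishing of long Hecke operators}

In this subsection we fix any place $y$ of $K$. The symbols $\varpi$, $\bS$, $\cN$, $\fU$, $W(1)$ refer to
$\GG_{K_y}$. We write $\cO$ for the ring of integers of $K_y$, and $\delta$ for the degree of its residue field
over $\fp$.

\begin{prop}\label{prop:vanish}
If $f\in\Theta$ is fixed by $\fU$, then $T_wf=0$ for all but finitely many $w\in W(1)$.
\end{prop}

The idea is to write $T_w$ as a product of operators $(g-1)^{p-1}$ and to compare two quantities. One is the
total amount by which these operators raise valuations, and it grows like $b_\fg$. The other is the total
pole order of the spinor to which they are applied, and it grows like $b_E$.

\begin{proof}
Every $w\in W(1)$ has a representative $\dot w=\lambda(\varpi)n$, with $\lambda\in X_*(\bS)$ and with $n$ in a
fixed finite subset of $\cN$. Fix a norm $|\cdot|$ on $X_*(\bS)\otimes\R$. We must show that $T_wf=0$ when
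$|\lambda|$ is large. Constants below may depend on $f$, but not on $w$. We write $m_+:=\max(m,0)$.

Choose a $K_y$-representation $E'$ such that $\GG_{K_y}\to\GL(E_{K_y}\oplus E')$ is a closed embedding, and
choose $\fU$-stable $\cO$-lattices $E_\cO\subset E_{K_y}$ and $E'_\cO\subset E'$. Let $J_r\subset G_y$ be the group
of elements that are congruent to $1$ modulo $\varpi^r$ on $E_\cO\oplus E'_\cO$. Fix $r_0\ge1$ such that
$J:=J_{r_0}$ lies in $\fU$ and stabilizes $L_*$. The $J_r$ with $r\ge r_0$ are normal in $\fU$.

\step1 We factor the Hecke operator.

Put $J':=J\cap\dot w\fU\dot w^{-1}$. The chain $J=J_{r_0}J'\supset J_{r_0+1}J'\supset\cdots$ reaches $J'$.
Refine it to a chain $J=A_0\supset A_1\supset\dots\supset A_m=J'$ in which each $A_l$ is normal of index $p$ in
$A_{l-1}$. Define $r_l\ge r_0$ by $J_{r_l}J'\supset A_{l-1}\supset A_l\supset J_{r_l+1}J'$. Then
$A_{l-1}=(J_{r_l}\cap A_{l-1})J'$, so we can choose $g_l\in J_{r_l}\cap A_{l-1}$ outside $A_l$.

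The products $g_1^{i_1}\cdots g_m^{i_m}$ with $0\le i_l<p$ represent $J/J'$. In $\fp[J]$ their sum is
\[\cT:=(g_1-1)^{p-1}\cdots(g_m-1)^{p-1}.\]
Hence $T_wf$ is a sum of $\fU$-translates of $\cT\dot wf$. Now $f$ is a linear combination of finitely many
$\theta_L$. By Lemma~\ref{lem:spinor} it suffices to show, for each fixed $L$, that
\begin{equation}\label{eq:goal}
\cT\sigma_{\dot wL}=0\qquad\text{when $|\lambda|$ is large.}
\end{equation}

\step2 We show that
\begin{equation}\label{eq:depth}
\sum_{l=1}^mr_l\ \ge\ \frac\delta4\,b_\fg(\lambda)-O(|\lambda|+1).
\end{equation}

By construction,
\[\sum_lr_l\ \ge\ \sum_{r\ge r_0}\#\{l:r_l\ge r\}=\sum_{r\ge r_0}\log_p[J_r:J_r\cap J'].\]
Choose a system of positive roots of $\bS$ for which $\lambda$ is dominant; there are finitely many such
systems. Let $\bN$ be the corresponding unipotent subgroup, with Lie algebra
$\fn=\bigoplus_{\alpha>0}\fg_\alpha$. There is an $\bS$-equivariant isomorphism of varieties $\eta:\fn\to\bN$
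with $\eta(0)=1$ \cite[\S21]{Bor}. It carries additive Haar measure to a Haar measure on $N:=\bN(K_y)$, since an
invariant top form on $\bN$ pulls back to a nowhere vanishing, hence constant, form on $\fn$.

Fix a lattice $\fn_\cO=\bigoplus_\alpha\fg_{\alpha,\cO}$. Both $\eta$ and $\eta^{-1}$ are given by polynomials,
in linear coordinates and in matrix entries respectively. So there is a constant $c_0$ such that
\[\eta(\varpi^{r+c_0}\fn_\cO)\subset J_r\cap N\subset\eta(\varpi^{r-c_0}\fn_\cO)\qquad\text{for all }r\ge r_0 .\]
Enlarging $c_0$, we may also assume that $N\cap n\fU n^{-1}\subset\eta(\varpi^{-c_0}\fn_\cO)$ for the finitely many
$n$. By equivariance,
\[N\cap\dot w\fU\dot w^{-1}\subset\eta\Big(\bigoplus_{\alpha>0}\varpi^{\ang{\alpha,\lambda}-c_0}\fg_{\alpha,\cO}\Big).\]
Comparing volumes in $N$ gives
\[\log_p[J_r:J_r\cap J']\ \ge\ \log_p[J_r\cap N:J_r\cap J'\cap N]\ \ge\
\delta\sum_{\alpha>0}\dim\fg_\alpha\cdot\big((\ang{\alpha,\lambda}-r)_+-2c_0\big).\]
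Sum this over $r_0\le r\le\max_\alpha\ang{\alpha,\lambda}$. The main term is
$\frac\delta2\sum_{\alpha>0}\dim\fg_\alpha\cdot\ang{\alpha,\lambda}^2=\frac\delta4b_\fg(\lambda)$, and
\eqref{eq:depth} follows.

\step3 We filter the spin module.

Let $\EE'$ be the projection of $L$ to the adeles away from $y$. It is compact, and it is also the projection of
$\dot wL$. Define a decreasing chain of compact subgroups of $\EE$ by
\[\EE^j:=\varpi^jE_\cO\times\EE'\quad(j\le0),\qquad\EE^j:=\varpi^jE_\cO\times0\quad(j>0).\]
Their union contains $\dot wL$. For $g\in J_r$ with $r\ge r_0$ we have
\begin{equation}\label{eq:raise}
g\EE^j=\EE^j,\qquad(g-1)\EE^j\subset\EE^{j+r}.
\end{equation}
Choose $c\ge0$ such that $\EE^j\subset L_*$ for $j>c$, and $(\EE^i,\EE^j)=0$ for $i+j>c$. The second condition
can be met because one of $i,j$ is then positive, so that only the place $y$ contributes to the pairing.

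We claim that
\begin{equation}\label{eq:kill}
v_1\cdots v_d\cdot1=0\ \text{ in $\Sp$}\qquad\text{if $v_i\in\EE^{a_i}$ and }\sum_ia_i>cd .
\end{equation}
We use induction on $d$, the case $d=0$ being vacuous. Some $a_i$ exceeds $c$, so $v_i\cdot1=0$. Moving $v_i$ to
the right, we express the product as a sum of terms $\pm(v_i,v_j)$ times the product of the other $d-2$ vectors
applied to $1$. If $(v_i,v_j)\ne0$, then $a_i+a_j\le c$. The remaining indices then have sum greater than
$cd-c\ge c(d-2)$, so the term vanishes by induction.

For integers $d\ge0$ and $a$, let $\Sp(d,a)\subset\Sp^{\otimes(p-1)}$ be the span of the tensors
\[\bigotimes_{h=1}^{p-1}\big(v_{h1}\cdots v_{hd}\cdot1\big)\qquad\text{with }v_{hi}\in\EE^{a_{hi}}\text{ and }
\sum_{h,i}a_{hi}\ge a .\]
By \eqref{eq:kill}, $\Sp(d,a)=0$ if $a>(p-1)cd$. Applying $g-1$ to such a tensor gives a telescoping sum. In
each term, $g-1$ acts on one of the vectors, and $g$ or $1$ acts on each of the others. So \eqref{eq:raise}
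gives $(g-1)\Sp(d,a)\subset\Sp(d,a+r)$ for $g\in J_r$. Therefore
\begin{equation}\label{eq:T}
\cT\,\Sp(d,a)\subset\Sp\Big(d,\ a+(p-1)\sum_lr_l\Big).
\end{equation}

\step4 We locate $\sigma_{\dot wL}$ in this filtration.

Choose a lattice $E_1\subset E_{K_y}$ that is the direct sum of its $\bS$-weight spaces and that contains the
$y$-projections of the finitely many $nL$. Choose $c_1$ with $\varpi^{c_1}E_1\subset E_\cO$. The $y$-projection
of $\dot wL$ lies in $\lambda(\varpi)E_1$. So for $j\le0$,
\[d_j:=\dim_{\fp}\dot wL/(\dot wL\cap\EE^j)\ \le\ \delta\sum_\chi\dim E_\chi\cdot(j+c_1-\ang{\chi,\lambda})_+ ,\]
where $\chi$ runs over the weights of $\bS$. Since $E$ is self-dual,
\[\sum_{j\le0}d_j\ \le\ \frac\delta2\sum_{\ang{\chi,\lambda}<0}\dim E_\chi\cdot\ang{\chi,\lambda}^2+O(|\lambda|+1)
=\frac\delta4\,b_E(\lambda)+O(|\lambda|+1).\]
The space $\dot wL/(\dot wL\cap L_*)$ has dimension
\[d\ \le\ d_0+\dim_{\fp}\EE^0/(\EE^0\cap L_*)=O(|\lambda|+1).\]
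Choose a basis of it adapted to the images of the $\dot wL\cap\EE^j$ for $j\le0$. Lift this basis to vectors
$v_i\in\dot wL\cap\EE^{a_i}$ with $a_i\le0$ as large as possible. Then $\#\{i:a_i<j\}\le d_j$ for each $j\le0$, so
$-\sum_ia_i\le\sum_{j\le0}d_j$. Hence
\begin{equation}\label{eq:pole}
\sigma_{\dot wL}\in\Sp\Big(d,\ (p-1)\sum_ia_i\Big),\qquad
\sum_ia_i\ \ge\ -\frac\delta4\,b_E(\lambda)-O(|\lambda|+1).
\end{equation}

\step5 We conclude.

By \eqref{eq:depth}, \eqref{eq:pole} and Lemma~\ref{lem:global},
\[\sum_ia_i+\sum_lr_l-cd\ \ge\ \frac\delta4(1-\kappa)\,b_\fg(\lambda)-O(|\lambda|+1).\]
As $\kappa<1$ and $b_\fg$ is positive definite, this is positive for large $|\lambda|$. By \eqref{eq:T} and
\eqref{eq:pole}, the vector $\cT\sigma_{\dot wL}$ then lies in some $\Sp(d,a)$ with $a>(p-1)cd$. That space is zero,
which proves \eqref{eq:goal}.
\end{proof}

\subsection{Admissibility}

We return to the notation of \S\ref{sec:notation} for $G=G_x$.

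\begin{prop}\label{prop:adm}
Let $y\ne x$, and let $f_0\in\Theta$ be a supersingular eigenvector for $G_y$. Then the $G$-subrepresentation
$V\subset\Theta$ generated by $f_0$ is admissible.
\end{prop}

\begin{proof}
Let $\cK^x$ be a compact open subgroup of $\GG(\A^x)$ that fixes $f_0$. It fixes all of $V$. Put
$\cK:=\fU\times\cK^x$. We show that all $f\in V^\fU$ are supported on one and the same finite subset of
$\GG(K)\backslash\GG(\A)/\cK$. By Lemma~\ref{lem:sub} this suffices.

Fix a maximal $K$-split torus of $\GG$ and a minimal parabolic $K$-subgroup containing it. For a dominant
cocharacter $\lambda$ of this torus, put $a_\lambda:=\lambda(\varpi)^{-1}\in G_x$. Reduction theory (\cite{Spr},
\cite[I.2.1]{MW}) provides a finite set $B\subset\GG(\A)$ such that
\[\GG(\A)=\bigcup_{\lambda\text{ dominant}}\ \bigcup_{b\in B}\GG(K)\,a_\lambda b\,\cK .\]
(This is the usual covering by a Siegel set. Its compact factor in the minimal parabolic subgroup has been
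moved to the right, which is possible because its conjugates by the $a_\lambda^{-1}$ stay bounded.) Only finitely
many dominant $\lambda$ have $\ang{\alpha,\lambda}$ below a given bound for all simple roots $\alpha$. So it is
enough to prove the following, for fixed $b\in B$ and a fixed simple root $\alpha$: if $\ang{\alpha,\lambda}$ is
large enough, then $f(a_\lambda b)=0$ for all $f\in V^\fU$.

Let $\bN$ be the unipotent radical of the standard maximal parabolic $K$-subgroup attached to $\alpha$, and write
$b=b_yb^y$. By Lemma~\ref{lem:jacquet} there is a finite sum
\[b_yf_0=\sum_i(n_i-1)\beta_if_0,\qquad n_i\in\bN(K_y),\quad\beta_i\in C[G_y].\]
Since $G_y$ commutes with $G_x$, the same identity holds with $f_0$ replaced by any $f\in V$. Thus
\[bf=\sum_i(n_i-1)f_i,\qquad f_i:=\beta_ib^yf .\]
For $f\in V^\fU$, all the $f_i$ are fixed by a compact open subgroup $\cK'=\cK'_x\times\cK'^{\,x}$ that does not
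depend on $f$.

The group $\bN(K)\bN(K_x)$ is dense in $\bN(\A)$, and $\bN(K)\backslash\bN(\A)$ is compact. So there is a compact
subgroup $N_0\subset\bN(K_x)$ with
\[\bN(\A)=\bN(K)\cdot\big(N_0\times(\bN(\A^x)\cap\cK'^{\,x})\big).\]
Every root in $\bN$ is at least $\ang{\alpha,\lambda}$ on $\lambda$. Hence $a_\lambda^{-1}N_0a_\lambda\subset\cK'_x$
once $\ang{\alpha,\lambda}$ is large. For such $\lambda$ we get
$a_\lambda n_i=n_ia_\lambda\in\bN(K)a_\lambda\cK'$, and therefore
\[f(a_\lambda b)=\sum_i\big(f_i(a_\lambda n_i)-f_i(a_\lambda)\big)=0 .\qedhere\]
\end{proof}

\subsection{Supersingular representations via theta functions}

\begin{theorem}\label{thm:wild}
Suppose that $\chr F=p$ and that $\bG$ is wild, absolutely simple, simply connected and isotropic. Then, over
some finite field of characteristic $p$, the group $G$ has an irreducible admissible supercuspidal
representation on which $Z(G)$ acts trivially.
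\end{theorem}

\begin{proof}
Fix a place $y\ne x$ of $K$. Let $C$ be a finite field of characteristic $p$ that contains the $|Z_k|$-th roots
of unity for both $G_x$ and $G_y$.

The non-zero representation $\Theta$ has a non-zero vector fixed by a pro-$p$ Iwahori subgroup of $G_y$. By
Proposition~\ref{prop:vanish} and Lemma~\ref{lem:noline}, we may apply Lemma~\ref{lem:eigen} to this vector. We
obtain a supersingular eigenvector $f_0\in\Theta$ for $G_y$. By Proposition~\ref{prop:adm}, $f_0$ generates an
admissible representation of $G$. By Lemma~\ref{lem:sub}, the latter has an irreducible admissible
subrepresentation $\pi\subset\Theta$.

Now apply Proposition~\ref{prop:vanish}, Lemma~\ref{lem:noline} and Lemma~\ref{lem:eigen} at the place $x$, to a
non-zero vector of $\pi^\fU$. They show that $\pi^\fU$ contains a supersingular eigenvector. So $\pi$ is
supercuspidal by Proposition~\ref{prop:crit}. The condition on the center holds by \eqref{eq:center}.
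\end{proof}

\end{document}
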